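\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Om}{\Omega}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\id}{\mathrm{id}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Extension and approximation in Hilbert space]{Quasisymmetric extension and bi-Lipschitz approximation in Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every quasisymmetric self-homeomorphism of an infinite-dimensional Hilbert space $H$ extends, quantitatively, to a quasisymmetric self-homeomorphism of $H\times\R$. The distortion of the extension is described by an average derivative of the boundary map. The main step is to show that solid homeomorphisms between domains in $H$ can be approximated by homeomorphisms that are bi-Lipschitz in the quasihyperbolic metrics. As applications, every quasi-isometry of $H$ is at bounded distance from a bi-Lipschitz homeomorphism, and every quasiplane admits a bi-Lipschitz reflection. These are infinite-dimensional counterparts of theorems of Beurling--Ahlfors, Ahlfors, Sullivan and Tukia--V\"ais\"al\"a.
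\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical theorem of A.~Beurling and L.~Ahlfors \cite{BA} says that quasisymmetric maps of the line extend to quasiconformal maps of the plane. Ahlfors \cite{A64} and L.~Carleson \cite{C} proved the corresponding statements for maps of $\R^2$ and $\R^3$. P.~Tukia and J.~V\"ais\"al\"a \cite{TV82,TV81} settled all dimensions, and also obtained a closely related approximation theorem. The terminology is recalled in Section~\ref{s:prelim}.

\begin{thm}[Tukia, V\"ais\"al\"a]\label{t:TV}
Let $n\geq2$.
\begin{enumerate}
\item Every $\eta$-quasisymmetric homeomorphism of $\R^n$ extends to an $\eta'$-quasisymmetric homeomorphism of $\R^{n+1}$, where $\eta'$ depends only on $\eta$ and $n$.
\item If $n\neq4$, then every $\varphi$-solid homeomorphism between proper subdomains of $\R^n$ lies within quasihyperbolic distance $\varepsilon$ of an $M$-quasihyperbolic homeomorphism, where $M=M(\varphi,\varepsilon,n)$.
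\end{enumerate}
\end{thm}

All notions in this theorem make sense in Banach spaces, where they are the basic objects of V\"ais\"al\"a's theory of free quasiconformality \cite{V90,V99}. Several problems of that theory have since been resolved; see for instance \cite{Naor,HHW,GHW}. To our knowledge, however, it has remained open whether either part of Theorem~\ref{t:TV} holds in an infinite-dimensional space, even in $\ell^2$. The known proofs rest on D.~Sullivan's deformation theory for Lipschitz embeddings \cite{Su}, on compactness of normalized families, and on a finite induction over families of disjoint Whitney cubes. None of these is available in infinite dimensions. The explicit extension of L.~Kovalev and J.~Onninen \cite{KO} avoids Sullivan's theory, but it concerns monotone mappings of $\R^n$.

In this paper we prove both parts of Theorem~\ref{t:TV} in Hilbert space. Throughout, $H$ is an infinite-dimensional real Hilbert space, not necessarily separable.

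We start from the average derivative of K.~Astala and F.~Gehring \cite{AG}, a geometric mean of the local stretching of a map. T.~Adamowicz, K.~F\"assler and B.~Warhurst \cite{AFW} carried its Koebe theorem over to the Heisenberg group by letting quasisymmetry stand in for missing Euclidean tools, and then treated it as a conformal density obeying a Harnack inequality. We take the same view. As $H$ carries no volume, we average over scales.

\begin{definition}\label{d:af}
Let $f:H\to H$ be an $\eta$-quasisymmetric homeomorphism, and fix $T=T(\eta)\geq2$ with $\eta(1/T)\leq1/2$. For $x\in H$ and $t>0$, we set $L_f(x,t):=\sup\{|f(y)-f(x)|:|y-x|\leq t\}$ and
\[
a_f(x,t):=\exp\left(\frac{1}{\log T}\int_t^{Tt}\log\frac{L_f(x,u)}{u}\,\frac{du}{u}\right).
\]
\end{definition}

Our main result realizes $a_f$ as the actual stretching of an extension of $f$.

\begin{thm}\label{t:main}
For every $\eta$ there exist $\eta'$ and $c\geq1$ such that every $\eta$-quasisymmetric homeomorphism $f:H\to H$ extends to an $\eta'$-quasisymmetric homeomorphism $F:H\times\R\to H\times\R$. The map $F$ preserves the two open half-spaces, is $c$-bi-Lipschitz in their hyperbolic metrics, and satisfies
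\begin{equation}\label{eq:main}
\frac1c\,a_f(x,|t|+|p-q|)\leq\frac{|F(p)-F(q)|}{|p-q|}\leq c\,a_f(x,|t|+|p-q|)
\end{equation}
for all distinct points $p=(x,t)$ and $q$.
\end{thm}

\noindent\textbf{Method of proof and applications.}
As in \cite{TV82}, we first write down a solid extension, here $(x,t)\mapsto(f(x),t\,a_f(x,t))$, and then correct it at small scales. Most of the work goes into the correction, which is provided by the following theorem.

\begin{thm}\label{t:approx}
For every $\varphi$ and $\varepsilon>0$ there is $M\geq1$ with the following property. If $f:\Om\to\Om'$ is a $\varphi$-solid homeomorphism between domains $\Om,\Om'\subsetneq H$, then there is an $M$-quasihyperbolic homeomorphism $h:\Om\to\Om'$ such that $k_{\Om'}(f(x),h(x))\leq\varepsilon$ for all $x\in\Om$.
\end{thm}

The proof does not patch together local homeomorphisms. We approximate $f$ and $f^{-1}$ separately by Lipschitz maps, which need not be injective. The two shears of V.~Klee \cite{Kl} turn these into a bi-Lipschitz map between neighbourhoods of the zero sections in $\Om\times H$ and $\Om'\times H$. An infinite cancellation in the manner of B.~Mazur \cite{Ma} then produces a bi-Lipschitz homeomorphism $\Om\times S\to\Om'\times S$, where $S$ is the unit sphere of $H$. The constants stay bounded because $S$ contains infinitely many disjoint balls of equal size. Finally, we remove the factor $S$ by a bi-Lipschitz homeomorphism $\Om\times S\to\Om$ close to the projection. This last step is a quantitative relative of the stability theorem of R.~Anderson and R.~Schori \cite{AS}.

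We in fact prove a version of Theorem~\ref{t:approx} for more general densities and for maps that are only approximately invertible (Theorem~\ref{t:general}). It has the following consequences.
\begin{itemize}
\item Proper subdomains of $H$ that are freely quasiconformally equivalent are quasihyperbolically equivalent (Corollary~\ref{c:fqc}).
\item Every quasi-isometry of $H$ is at bounded distance from a bi-Lipschitz homeomorphism. Every uniform homeomorphism of $H$ is a uniform limit of bi-Lipschitz ones (Corollary~\ref{c:qi}).
\item The image of a hyperplane under a quasisymmetric homeomorphism of $H$ admits a bi-Lipschitz reflection (Corollary~\ref{c:reflection}). In the plane this is a theorem of Ahlfors \cite{A63}.
\end{itemize}

\noindent\textbf{Structure of the paper.}
Section~\ref{s:prelim} fixes the terminology. Theorem~\ref{t:approx} is proved in Section~\ref{s:approx}, and Theorem~\ref{t:main} is deduced from it in Section~\ref{s:extension}. The applications are collected in Section~\ref{s:applications}.

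\section{Definitions and preliminaries}\label{s:prelim}

This section contains the notation and the few standard facts that we need.

\subsection{Lipschitz maps}
For a map $h$ between metric spaces, we write
\[
\Lip h(x):=\limsup_{y\to x}\frac{d(h(x),h(y))}{d(x,y)}.
\]
This quantity is submultiplicative under composition. If the source is a length space and $\Lip h\leq M$ at every point, then $h$ is $M$-Lipschitz. We call a homeomorphism $h$ \emph{pointwise $M$-bi-Lipschitz} if $\Lip h\leq M$ and $\Lip h^{-1}\leq M$ everywhere. The following theorem can be found in \cite[Chapter~1]{BL}.

\begin{thm}[Kirszbraun]\label{t:K}
An $L$-Lipschitz map from a subset of a Hilbert space into a Hilbert space has an $L$-Lipschitz extension to the whole space.
\end{thm}

\subsection{Gauges and conformal metrics}
A \emph{domain} is a nonempty connected open set. A \emph{gauge} on a domain $\Om\subset H$ is a $1$-Lipschitz function $s:H\to[0,\infty)$ with $\Om=\{s>0\}$. The density $1/s$ defines the length metric
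\[
k(x,y):=\inf_\gamma\int_\gamma\frac{|dz|}{s(z)},
\]
where $\gamma$ runs over the rectifiable curves joining $x$ to $y$ in $\Om$. For $s=\dist(\cdot,H\setminus\Om)$ this is the \emph{quasihyperbolic metric} $k_\Om$, which in a half-space is the hyperbolic metric. Positive constants are gauges on $H$. Integration along curves gives
\begin{equation}\label{eq:k}
\begin{gathered}
|x-y|\leq(e^{k(x,y)}-1)\,s(x),\qquad s(y)\leq e^{k(x,y)}s(x),\\
k(x,y)\leq 2|x-y|/s(x)\quad\text{if }|x-y|\leq s(x)/2.
\end{gathered}
\end{equation}
Moreover, $k(x,y)/|x-y|\to1/s(x)$ as $y\to x$. The metric of a second gauged domain $(\Om',s')$ is denoted by $k'$. A product $\Om\times X$ with a metric space $X$ carries the sum of $k$ and the metric of $X$.

\subsection{Quasisymmetric, solid and quasihyperbolic mappings}
The letters $\eta$ and $\varphi$ always denote homeomorphisms of $[0,\infty)$. A homeomorphism $f$ between Hilbert spaces is \emph{$\eta$-quasisymmetric} if
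\[
\frac{|f(x)-f(y)|}{|f(x)-f(z)|}\leq\eta\left(\frac{|x-y|}{|x-z|}\right)\quad\text{whenever }x\neq z.
\]
Its inverse is then quasisymmetric as well, quantitatively. A homeomorphism $f:\Om\to\Om'$ between proper subdomains is \emph{$\varphi$-solid} if $f$ and $f^{-1}$ have modulus of continuity $\varphi$ in the quasihyperbolic metrics. It is \emph{$M$-quasihyperbolic} if it is $M$-bi-Lipschitz in these metrics. Since they are length metrics, $f$ is solid, quantitatively, as soon as $f$ and $f^{-1}$ are uniformly continuous.

\begin{definition}
Let $(\Om,s)$ and $(\Om',s')$ be gauged domains and $\delta\geq0$. A map $f:\Om\to\Om'$, not necessarily continuous, is a \emph{$(\varphi,\delta)$-map} if
\[
k'(f(x),f(y))\leq\varphi(k(x,y))+\delta\quad\text{for all }x,y\in\Om.
\]
It is a \emph{$(\varphi,\delta)$-equivalence} if there is also a $(\varphi,\delta)$-map $g:\Om'\to\Om$ with $k(g(f(x)),x)\leq\delta$ and $k'(f(g(y)),y)\leq\delta$ for all $x\in\Om$ and $y\in\Om'$.
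\end{definition}

\begin{quote}\textbf{Convention.}
In Section~\ref{s:approx}, the constants implicit in $\lesssim$ and $\simeq$, and in the words ``bounded'' and ``Lipschitz'', are absolute unless we say otherwise. In Sections~\ref{s:extension} and~\ref{s:applications} they may depend on $\eta$. When two sets of data are compared, $\Delta X$ is the difference of the two values of a quantity $X$.
\end{quote}

\section{Bi-Lipschitz approximation of solid mappings}\label{s:approx}

In this section we prove the following statement. It contains Theorem~\ref{t:approx}, because a $\varphi$-solid homeomorphism is a $(\varphi,\delta)$-equivalence for every $\delta$.

\begin{thm}\label{t:general}
For every $\varphi$ and $\varepsilon>0$ there exist $\delta>0$ and $M\geq1$ such that the following holds. If $f:\Om\to\Om'$ is a $(\varphi,\delta)$-equivalence between gauged domains in $H$, then there is an $M$-bi-Lipschitz homeomorphism $h:(\Om,k)\to(\Om',k')$ with $k'(f(x),h(x))\leq\varepsilon$ for all $x\in\Om$.
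\end{thm}

Sections~\ref{ss:op} and~\ref{ss:factor} identify $\Om\times S$ with $\Om$. Sections~\ref{ss:lip} and~\ref{ss:stable}, which are independent of them, identify $\Om\times S$ with $\Om'\times S$.

\subsection{Almost orthogonal directions}\label{ss:op}
The first lemma selects, in a Lipschitz way, a unit vector supported in the tail of a given sequence.

\begin{lemma}\label{l:tail}
There is a Lipschitz map $c$ from $\ell^2$ to its unit sphere such that $c_n(b)\geq0$ and $\sum_{n\geq1}c_n(b)|b_n|\leq1/10$ for all $b\in\ell^2$.
\end{lemma}

\begin{proof}
Let $\kappa=1/10$ and $\tau_n=(\sum_{i\geq n}b_i^2)^{1/2}$. Set
\[
a_1=\kappa,\quad a_n=\min\{|b_{n-1}|,\kappa\}\ \ (n\geq2),\quad\theta_n=(1-\tau_n/\kappa)_+,\quad\tilde c_n=a_n\theta_n.
\]
Let $n_0$ be the first index with $\tau_{n_0}<\kappa$. Then $\theta_n=0$ for $n<n_0$, and
\[
\sum_{n\geq n_0}a_n^2\leq2\kappa^2,\qquad\sum_n\tilde c_n|b_n|\leq\kappa|\tilde c|.
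\]
Let $n_1$ be the first index with $\tau_{n_1}\leq\kappa/2$. Either $a_{n_1}=\kappa$, or $n_1\geq2$ and $\sum_{n\geq n_1}a_n^2=\tau_{n_1-1}^2>\kappa^2/4$. Since $\theta_n\geq1/2$ for $n\geq n_1$, we get $|\tilde c|\geq\kappa/4$ in both cases.

Consider a second sequence $b'$, and assume by symmetry that $n_0\leq n_0'$. Then $\theta-\theta'$ is supported in $\{n\geq n_0\}$ and is at most $|b-b'|/\kappa$ in absolute value. Hence
\[
|\tilde c-\tilde c'|\leq|a(\theta-\theta')|+|(a-a')\theta'|\leq(\sqrt2+1)|b-b'|,
\]
and $c=\tilde c/|\tilde c|$ has the required properties.
\end{proof}

Fix $e\in S$ and linear isometric embeddings $V_n:H\to H$, $n\geq1$, whose ranges are orthogonal to each other and to $e$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Let $\mathcal O$ be the group of orthogonal operators $u$ on $H$ with $\|u-I\|_2<\infty$, endowed with the metric $\|u-u'\|_2$. The next lemma is a Lipschitz form of N.~Kuiper's contraction \cite{Ku}, restricted to $\mathcal O$.

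\begin{lemma}\label{l:kuiper}
There are invertible operators $K_\nu(u)$, for $\nu\in[0,1]$ and $u\in\mathcal O$, such that $K_0(u)=I$, $K_1(u)=u$, and the maps $(\nu,u)\mapsto K_\nu(u)^{\pm1}$ are bounded and Lipschitz in the operator norm.
\end{lemma}

\begin{proof}
The sequence $b_n=\|(u-I)V_n\|_2$ belongs to $\ell^2$ and is a $1$-Lipschitz function of $u$. Thus $W=\sum_nc_n(b)V_n$ is an isometric embedding that depends on $u$ in a Lipschitz way, and $\|(u-I)W\|\leq1/10$. Put $p=WW^*$, $q=I-p$ and $a=I+q(u-I)q$. As $u$ is orthogonal,
\[
\|p(u-I)\|=\|(u^*-I)p\|=\|(u-I)p\|\leq1/10.
\]
Hence $\|u-a\|\leq1/5$, and the segment from $a$ to $u$ consists of operators whose inverses have norm at most $5/4$. It remains to join $I$ to $a$.

Let $R_\theta$ be the rotation of $H\oplus H$ through the angle $\theta\in[0,\pi/2]$, and let
\[
C_\theta=(a\oplus I)R_\theta(a^{-1}\oplus I)R_{-\theta},\qquad
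Z_\theta=(C_\theta\oplus C_\theta\oplus\cdots)(I\oplus C_\theta\oplus C_\theta\oplus\cdots).
\]
The operators $Z_\theta$ act on $\ell^2(H)$. Since $C_0=I$ and $C_{\pi/2}=a\oplus a^{-1}$, we have $Z_0=I$ and $Z_{\pi/2}=a\oplus I\oplus I\oplus\cdots$. Each $Z_\theta^{\pm1}$ preserves $\ell^2(qH)$ and is the identity on $\ell^2(pH)$. The operator
\[
J(x_0,x_1,\dots)=qx_0+W\sum_{n\geq1}V_nqx_n
\]
is isometric on $\ell^2(qH)$ and vanishes on $\ell^2(pH)$. Therefore the operators $I+J(Z_\theta-I)J^*$ join $I$ to $a$, and their inverses are $I+J(Z_\theta^{-1}-I)J^*$. All factors in these formulas are bounded and Lipschitz in $(\theta,u)$.
\end{proof}

\subsection{Removing a sphere factor}\label{ss:factor}
We use the parallel transport map from $L^2$-paths in a Lie algebra to the group. For compact groups it is familiar from the work of C.-L.~Terng and G.~Thorbergsson \cite{TT}.

Let $\mathfrak o$ be the Hilbert space of skew-adjoint Hilbert--Schmidt operators on $H$, and let $\mathcal L=L^2([0,1];\mathfrak o)$. For $\xi\in\mathcal L$, the equation $\dot u_\xi=\xi u_\xi$, $u_\xi(0)=I$, has a unique absolutely continuous solution, and its values are orthogonal. The derivative of $u_\xi^{-1}u_\zeta$ is $u_\xi^{-1}(\zeta-\xi)u_\zeta$, so
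\[
\sup_t\|u_\xi(t)-u_\zeta(t)\|_2\leq|\xi-\zeta|.
\]
In particular, $U(\xi):=u_\xi(1)$ defines a $1$-Lipschitz map $\mathcal L\to\mathcal O$. Set
\[
\xi*\zeta:=\xi+u_\xi\zeta u_\xi^{-1},\qquad\zeta^-:=-u_\zeta^{-1}\zeta u_\zeta.
\]
Then $u_{\xi*\zeta}=u_\xi u_\zeta$ and $u_{\zeta^-}=u_\zeta^{-1}$, so $*$ is a group law with inverse $\zeta\mapsto\zeta^-$. Inversion preserves the norm and is Lipschitz on bounded sets. Moreover,
\begin{equation}\label{eq:star}
|\xi*\zeta-\xi|=|\zeta|,\qquad|\xi*\zeta-\xi'*\zeta'|\leq(1+2|\zeta|)|\xi-\xi'|+|\zeta-\zeta'|.
\end{equation}

The following lemma is a form of the Lipschitz contractibility of $S$, which is due to B.~Nowak \cite{No}; see also \cite{BS}.

\begin{lemma}\label{l:section}
There is a bounded Lipschitz map $\sigma:S\to\mathcal L$ with $U(\sigma(w))e=w$ for all $w\in S$.
\end{lemma}

\begin{proof}
For $v,w\in S$ at an angle $\theta\leq2\pi/3$, define $\rho(v,w)\in\mathfrak o$ by
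\[
\rho(v,w)x=\frac{\theta}{\sin\theta}\big(\langle x,v\rangle w-\langle x,w\rangle v\big).
\]
This is a bounded Lipschitz function of $(v,w)$, and $\exp(\rho(v,w))v=w$. Given $w\in S$, let $b_n=|V_n^*w|$ and $v=\sum_nc_n(b)V_ne$. Then $v\in S$ is Lipschitz in $w$, $v\perp e$, and $|\langle v,w\rangle|\leq1/10$. Regarding elements of $\mathfrak o$ as constant paths, we take $\sigma(w)=\rho(v,w)*\rho(e,v)$.
\end{proof}

We can now absorb a sphere of any radius $r$ into $H$. Since a gauge need not be constant, the construction has to be Lipschitz in $r$ as well. This is the purpose of Lemma~\ref{l:kuiper}.

\begin{proposition}\label{p:family}
There are an absolute constant $C_0$ and bijections $A_r:H\times S\to H$, $r>0$, such that
\begin{gather}
|A_r(x,w)-A_r(x',w')|\simeq|x-x'|+r|w-w'|,\label{eq:A1}\\
|A_r(x,w)-A_{r'}(x,w)|\leq C_0|r-r'|.\label{eq:A2}
\end{gather}
With $A_0(x,w):=x$, inequality \eqref{eq:A2} holds for all $r,r'\geq0$.
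\end{proposition}

\begin{proof}
The Hilbert spaces $H$ and $\bigoplus_{j\in\Z}\mathcal L$ have the same dimension. We identify them and write $x=(2^j\xi_j)_{j\in\Z}$. Let
\[
\nu_j=\min\{1,(2^{1-j}r-1)_+\}.
\]
If $2^{m-1}\leq r\leq2^m$, then $\nu_j=0$ for $j>m$ and $\nu_j=1$ for $j<m$. Write $[v]=v/|v|$. Starting from $w_j=w$ for large $j$, define by downward recursion
\[
w_{j-1}=\big[K_{\nu_j}(U(\xi_j))^{-1}w_j\big],\qquad\zeta_j=\xi_j*\big(\nu_j\sigma(w_{j-1})\big),
\]
and put $A_r(x,w)=(2^j\zeta_j)_j$. Note that $w_m=w$ and $\zeta_j=\xi_j$ for $j>m$. By \eqref{eq:star}, the point $A_r(x,w)$ lies in $H$ and $|A_r(x,w)-x|\lesssim r$.

For $j<m$ we have $U(\zeta_j)e=U(\xi_j)w_{j-1}=w_j$. Thus $(x,w)$ is recovered from $(\zeta_j)$ by
\begin{equation}\label{eq:inverse}
\begin{gathered}
w_j=U(\zeta_j)e\quad(j<m),\qquad\xi_j=\zeta_j*\big(\nu_j\sigma(w_{j-1})\big)^-\quad(j\leq m),\\
w=\big[K_{\nu_m}(U(\xi_m))w_{m-1}\big],\qquad\xi_j=\zeta_j\quad(j>m).
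\end{gathered}
\end{equation}
Conversely, for an arbitrary point $(2^j\zeta_j)\in H$, these formulas define a pair $(x,w)\in H\times S$ with $U(\xi_j)w_{j-1}=U(\zeta_j)e=w_j$ for $j<m$. This pair is therefore mapped to the given point, and $A_r$ is bijective. From \eqref{eq:inverse} we read off
\[
|\Delta\xi_j|\lesssim|\Delta\zeta_j|+|\Delta\zeta_{j-1}|,\qquad|\Delta w|\lesssim|\Delta\zeta_m|+|\Delta\zeta_{m-1}|,
\]
which gives the lower bound in \eqref{eq:A1}.

For the upper bounds, compare two triples $(x,w,r)$ with both radii in $[2^{m-1},2^m]$. We have $|\Delta w_{m-1}|\lesssim|\Delta w|+|\Delta\xi_m|+|\Delta\nu_m|$. For $j<m$, orthogonality of $U(\xi_j)$ gives $|\Delta w_{j-1}|\leq|\Delta w_j|+|\Delta\xi_j|$, with no multiplicative loss. Hence, for $j\leq m$,
\[
2^j|\Delta\zeta_j|\lesssim\sum_{i=j}^m2^{j-i}\,2^i|\Delta\xi_i|+2^j\big(|\Delta w|+|\Delta\nu_m|\big).
\]
Young's inequality for convolutions yields $|\Delta A|\lesssim|\Delta x|+r|\Delta w|+|\Delta r|$. This proves \eqref{eq:A1}. It also proves \eqref{eq:A2} on each closed dyadic interval, and hence on $(0,\infty)$. The case $r'=0$ follows by passing to the limit.
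\end{proof}

\begin{thm}\label{t:factor}
Let $(\Om,s)$ be a gauged domain and $0<\varepsilon\leq1$. There is a pointwise $(C/\varepsilon)$-bi-Lipschitz homeomorphism $\Theta:\Om\times S\to(\Om,k)$, with $C$ absolute, such that $k(\Theta(x,w),x)\leq\varepsilon$ for all $(x,w)$.
\end{thm}

\begin{proof}
We may assume $C_0\geq1$. Let $r(z)=\varepsilon s(z)/(2C_0)$. By \eqref{eq:A2}, the map $z\mapsto A_{r(z)}(x,w)$ is a $\frac12$-contraction of $H$. Let $z=\Theta(x,w)$ be its fixed point. The equation $z=A_{r(z)}(x,w)$ implies $|z-x|\leq\varepsilon s(z)/2$. Thus $z\in\Om$ if and only if $x\in\Om$, and in that case $s(z)\simeq s(x)$ and $k(z,x)\leq\varepsilon$. Each $z\in\Om$ has exactly one preimage, namely $A_{r(z)}^{-1}(z)$.

If $z'=\Theta(x',w')$, then $|z'-A_{r(z)}(x',w')|\leq|z-z'|/2$ by \eqref{eq:A2}. So \eqref{eq:A1} gives
\[
|z-z'|\simeq|x-x'|+\varepsilon s(z)|w-w'|.
\]
Dividing by $s(z)$ completes the proof.
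\end{proof}

\subsection{Approximation by Lipschitz maps}\label{ss:lip}
A uniformly continuous map of $H$ can be approximated by restricting it to a net and applying Theorem~\ref{t:K}; see \cite[Chapter~2]{BL}. On a gauged domain, such a restriction is controlled only at short distances. We therefore first compose with the Gaussian embedding of I.~Schoenberg \cite{Sch}, whose image is bounded. It is the smooth map
\[
\gamma:H\to\mathcal F:=\bigoplus_{n\geq0}H^{\otimes n},\qquad\gamma(z)=e^{-|z|^2/2}\big(z^{\otimes n}/\sqrt{n!}\big)_{n\geq0},
\]
and it satisfies $\langle\gamma(z),\gamma(z')\rangle=e^{-|z-z'|^2/2}$.

\begin{lemma}\label{l:gauss}
On the set $\{y\in\mathcal F:\dist(y,\gamma(H))<1/100\}$ there is a locally $2$-Lipschitz map $R$ into $H$ such that $|R(y)-z|\leq2|y-\gamma(z)|$ whenever $|y-\gamma(z)|<1/100$.
\end{lemma}

\begin{proof}
Differentiating the kernel gives $D\gamma^*\gamma=0$, $D\gamma^*D\gamma=I$, $\langle D^2\gamma[v,v'],\gamma\rangle=-\langle v,v'\rangle$ and $|D^2\gamma[v,v']|\leq\sqrt3|v||v'|$. Let $P_y(z)=z+D\gamma(z)^*y$. Then
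\[
\langle DP_y(z)v,v'\rangle=\langle D^2\gamma(z)[v,v'],\,y-\gamma(z)\rangle.
\]
Suppose $|y-\gamma(z_0)|<1/100$. Then $P_y$ is $\frac12$-Lipschitz on $\overline B(z_0,1/5)$ and moves $z_0$ by at most $|y-\gamma(z_0)|$. It therefore has a unique fixed point $R(y)$ in this ball, and $|R(y)-z_0|\leq2|y-\gamma(z_0)|$. By the formula for the kernel, any other admissible centre lies within $1/40$ of $z_0$, so it yields the same fixed point. Since $|P_y-P_{y'}|\leq|y-y'|$, the map $R$ is locally $2$-Lipschitz.
\end{proof}

\begin{proposition}\label{p:lip}
There are absolute constants $\delta_0>0$ and $C_1$ such that the following holds for $0<\delta\leq\delta_0$. For every $(\varphi,\delta)$-map $f:\Om\to\Om'$ there is a map $\tilde f:(\Om,k)\to(\Om',k')$ with $k'(\tilde f,f)\leq C_1\delta$, which is Lipschitz with a constant depending only on $\varphi$ and $\delta$.
\end{proposition}

\begin{proof}
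Choose $0<\theta\leq1/2$ with $\varphi(2\theta)\leq\delta$, and set $r=\theta s$ and $\mu=4\delta\,s'\circ f$. If $\delta_0$ is small, \eqref{eq:k} shows that
\begin{equation}\label{eq:harnack}
|f(x)-f(z)|\leq\mu(z)\quad\text{and}\quad\tfrac12\leq\mu(x)/\mu(z)\leq2\qquad\text{if }|x-z|\leq r(z).
\end{equation}
In place of Whitney cubes we use the sets
\[
E_{ij}=\{x\in\Om:2^i\leq r(x)<2^{i+1},\ 2^j\leq\mu(x)<2^{j+1}\},\qquad i,j\in\Z.
\]
Let $b_i=2^i/1000$ and $m_j=1000\cdot2^j$. For each nonempty $E_{ij}$, take a maximal $b_i$-separated subset $N_{ij}$. The map $z\mapsto\gamma(f(z)/m_j)$ is $2^{1-i}$-Lipschitz on $N_{ij}$. Indeed, its values at two points differ by at most $2/1000$ if the points are within distance $2^i$, and by at most $2$ otherwise. Let $\Gamma_{ij}:H\to\mathcal F$ be an extension given by Theorem~\ref{t:K}.

If $|x-z|<3b_i$ with $z\in N_{ij}$, then $|\Gamma_{ij}(x)-\gamma(f(z)/m_j)|<6/1000$. Hence $f_{ij}=m_j\,R\circ\Gamma_{ij}$ is defined on $W_{ij}=\{x:\dist(x,N_{ij})<3b_i\}\subset\Om$. On this set, Lemma~\ref{l:gauss} and \eqref{eq:harnack} give
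\[
|f_{ij}-f|\lesssim2^j,\qquad\Lip f_{ij}\lesssim2^{j-i},\qquad r\simeq2^i,\qquad\mu\simeq2^j.
\]
By the last two relations and \eqref{eq:harnack}, each point of $\Om$ has a neighbourhood that meets only boundedly many $W_{ij}$.

The function $\psi_{ij}=(2-\dist(\cdot,N_{ij})/b_i)_+$ is $b_i^{-1}$-Lipschitz, is supported in $W_{ij}$, and is at least $1$ on $E_{ij}$. Set $\tilde f=\sum\psi_{ij}f_{ij}/\sum\psi_{ij}$. Then $|\tilde f-f|\lesssim\mu$. Applying the product rule at $x$ to $\tilde f-f(x)$, we also get $\Lip\tilde f(x)\lesssim\mu(x)/r(x)$ with respect to the norm. For small $\delta_0$, both claims now follow from \eqref{eq:k}.
\end{proof}

\subsection{Homeomorphisms of products with a sphere}\label{ss:stable}
We now turn a pair of approximately inverse Lipschitz maps into a homeomorphism.

\begin{proposition}\label{p:stable}
For every $\varphi$ and $\varepsilon>0$ there are $\delta\in(0,\varepsilon]$ and $M\geq1$ such that the following holds. If $f:\Om\to\Om'$ is a $(\varphi,\delta)$-equivalence, then there is a pointwise $M$-bi-Lipschitz homeomorphism $\Lambda=(\Lambda_1,\Lambda_2):\Om\times S\to\Om'\times S$ with $k'(\Lambda_1(x,w),f(x))\leq\varepsilon$ for all $(x,w)$.
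\end{proposition}

\begin{proof}
Let $\omega(t)=\exp(\varphi(3t)+t)-1$. Choose positive numbers $t_5,t_4,\dots,t_1$, in this order, such that
\[
3n_0t_5\leq\varepsilon,\qquad t_5+\omega(t_5)<\tfrac12,\qquad t_i+\omega(t_i)\leq t_{i+1}/100\quad(1\leq i\leq4).
\]
Here $n_0$ is an absolute positive integer that will appear in Step~3. Put $\delta=\min\{\delta_0,t_1/(C_1+2)\}$. In the rest of the proof, Lipschitz constants may depend on $\varphi$ and $\varepsilon$. Let $g$ be an approximate inverse of $f$, as in the definition of an equivalence, and let $\tilde f,\tilde g$ be given by Proposition~\ref{p:lip}.

\medskip
{\sc Step 1: two shears.}
Consider $x\in\Om$, $y\in\Om'$ and $w,v\in B(0,1/2)\subset H$ related by
\begin{equation}\label{eq:klee}
y=\tilde f(x)+s'(\tilde f(x))\,w,\qquad x=\tilde g(y)+s(\tilde g(y))\,v.
\end{equation}
The pair $(x,w)$ determines first $y$ and then $v$, and symmetrically for $(y,v)$. Hence $\Phi(x,w)=(y,v)$ is a homeomorphism between open subsets of $\Om\times H$ and $\Om'\times H$. It is pointwise bi-Lipschitz, because $\tilde f,\tilde g,s,s'$ are Lipschitz and \eqref{eq:klee} implies $s'(y)\simeq s'(\tilde f(x))$ and $s(x)\simeq s(\tilde g(y))$.

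Let $t_1\leq t\leq t_5$, $x\in\Om$ and $|w|\leq t$, and define $y,v$ by \eqref{eq:klee}. Then
\begin{equation}\label{eq:position}
k'(y,f(x))\leq2t+C_1\delta\leq3t.
\end{equation}
Consequently $k(\tilde g(y),x)\leq C_1\delta+\varphi(3t)+2\delta\leq\varphi(3t)+t$, and so $|v|\leq\omega(t)<1/2$. The same holds with the roles reversed. In particular, $\Phi$ and $\Phi^{-1}$ are defined on $\Om\times\overline B(0,t_5)$ and $\Om'\times\overline B(0,t_5)$, respectively.

Now enlarge the fibre to $E=H\oplus H$, and let $\Phi$ leave the new coordinate unchanged. For $v_0\in\{0\}\oplus H$ and $1\leq i\leq4$, we obtain
\begin{equation}\label{eq:nest}
\begin{aligned}
\Phi\big(\Om\times\overline B(v_0,t_i)\big)&\subset\Om'\times\overline B(v_0,t_{i+1}/100),\\
\Phi^{-1}\big(\Om'\times\overline B(v_0,t_i)\big)&\subset\Om\times\overline B(v_0,t_{i+1}/100).
\end{aligned}
\end{equation}
Identify $S$ with $E\cup\{\infty\}$ by stereographic projection, and write
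\[
P=\Om\times S,\qquad Q=\Om'\times S,\qquad B_t=B(0,t)\subset E.
\]
If $X\subset\Om\times\overline B_{t_4}$ is closed in $P$, then $\Phi(X)$ is closed in $Q$. Indeed, it is the preimage of $X$ under the continuous map $\Phi^{-1}$ on the closed set $\Om'\times\overline B_{t_5}$. The analogous statement holds for $\Phi^{-1}$.

We call the following maps \emph{elementary}: the restriction of $\Phi$ to $\Om\times B_{t_5}$, its inverse, and the self-maps $\id\times\theta$ of $P$ or $Q$, where $\theta$ is a bi-Lipschitz homeomorphism of $S$ with constant controlled by $\varphi$ and $\varepsilon$. Below we glue spaces from open subsets of $P$ and $Q$. We write $Y\cong Y'$ if there is a bijection $Y\to Y'$ which, read in these pieces, is locally a composition of an absolutely bounded number of elementary maps.

\medskip
{\sc Step 2: two surgeries that cancel.}
For $p,q\in E$ and $\beta>0$ there is a bi-Lipschitz homeomorphism of $E$ that translates $B(p,2\beta)$ onto $B(q,2\beta)$ and is the identity outside the $3\beta$-neighbourhood of $[p,q]$. It is the time-one flow of a Lipschitz cut-off of the constant field $q-p$, and its constant depends only on $|p-q|/\beta$. We call it a \emph{slide}.

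Fix $v_0\in\{0\}\oplus H$ with $|v_0|=t_3$, and set
\[
D_1=S\setminus B_{t_4/2},\qquad D_2=\overline B(v_0,t_3/100),\qquad\mathcal A=B_{t_4}\setminus\overline B_{t_4/2}.
\]
The sets $D_1$, $D_2$ and $\overline B_{t_1}$ are disjoint. There is a bi-Lipschitz homeomorphism $\tau$ of $S$ that is the identity on $B_{t_2}$ and maps $D_1$ into $B(v_0,t_2)$. To construct it, invert in the unit sphere, so that $D_1$ becomes $\overline B_{2/t_4}$. Shrink this ball radially and slide it to $v_0/|v_0|^2$, with both moves supported in $B_{1/t_2}$. By \eqref{eq:nest}, the map $\Psi=\Phi^{-1}\circ(\id\times\tau)$ embeds $\Om'\times D_1$ into $\Om\times D_2$.

Consider the following two operations on $P$.
\begin{enumerate}
\item[(I)] Remove $\Om\times(S\setminus B_{t_4})$ and glue in $Q\setminus\Phi(\Om\times\overline B_{t_4/2})$. Each $p\in\Om\times\mathcal A$ is identified with the point $\Phi(p)$ of the new piece.
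\item[(II)] Remove $\Psi(\Om'\times(S\setminus B_{t_4}))$ and glue in a copy of $P\setminus\Phi^{-1}(\Om'\times\overline B_{t_4/2})$. For $q\in\Om'\times\mathcal A$, the point $\Psi(q)$ is identified with the point $\Phi^{-1}(q)$ of the new piece.
\end{enumerate}
All the pieces are open, by Step~1. Operation (I) takes place in $\Om\times D_1$, and (II) in $\Om\times D_2$.

Operation (I) alone turns $P$ into $Q$: use $\Phi$ on the old piece and the identity on the new one. Under this identification, (II) removes $\Om'\times\tau(S\setminus B_{t_4})$ from $Q$. After we apply $\id\times\tau^{-1}$, the result of both operations is thus $\Om'\times B_{t_4}$ glued by $\Phi^{-1}$ to $P\setminus\Phi^{-1}(\Om'\times\overline B_{t_4/2})$. This is $P$ again. On $\Om\times B_{t_1}$, the resulting identification is $\Phi^{-1}\circ(\id\times\tau^{-1})\circ\Phi$, which is the identity by \eqref{eq:nest}. We have shown:
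\begin{enumerate}
\item[(a)] performing (I) gives a space $\cong Q$;
\item[(b)] performing (I) and (II) gives a space $\cong P$, by a map that is the identity on $\Om\times B_{t_1}$.
\end{enumerate}

\medskip
{\sc Step 3: infinite repetition.}
Let $e_j,e_j'$, $j\geq0$, be an orthonormal family in $v_0^\perp\subset E$. Consider the M\"obius maps
\[
\mu_j(w)=e_j+\frac{t_1}{20}\frac{w}{|w|^2},
\]
which are uniformly bi-Lipschitz on $S$. Let (I)$_j$ and (II)$_j$ be the operations obtained by transporting (I) and (II) by $\id\times\mu_j$. The $j$-th pair of operations, and the identification in (b) that undoes it, affect only the part of $P$ over $\mu_j(S\setminus B_{t_1})=\overline B(e_j,1/20)$. These balls are at mutual distance greater than $1$, so we may treat all $j$ simultaneously.

Let $Y$ be obtained from $P$ by performing (I)$_j$ and (II)$_j$ for all $j\geq1$. Let $Y^+$ be obtained by performing (I)$_0$ in addition. By (a) and (b),
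\[
Y\cong P\qquad\text{and}\qquad Y^+\cong Q.
\]

We claim that $Y^+\cong Y$. Put $\beta=t_1/(10t_4)$. Then $\mu_j(D_1)=\overline B(e_j,\beta)$, whereas
\[
\dist(\mu_j(D_2),v_0^\perp)\geq t_1/(40t_3)\geq25\beta.
\]
The segments $[e_j,e_j']$, $j\geq0$, lie in $v_0^\perp$ at mutual distance at least $1$, and so do the segments $[e_j',e_{j+1}]$. Slide simultaneously along the first family, and then along the second. This gives a bi-Lipschitz homeomorphism $\theta$ of $S$ that satisfies $\theta\circ\mu_j=\mu_{j+1}$ near $D_1$ for every $j\geq0$, and is the identity near each $\mu_j(D_2)$. Use $\id\times\theta$ on what remains of $P$, send the piece glued in by (I)$_j$ identically to the one glued in by (I)$_{j+1}$, and fix the pieces of type (II). This proves the claim.

We obtain a bijection $\Lambda:P\to Q$ that is locally a composition of at most $n_0$ elementary maps, with $n_0$ absolute. It is therefore a pointwise $M(\varphi,\varepsilon)$-bi-Lipschitz homeomorphism. Finally, assign to $(x,w)\in P$ the point $f(x)\in\Om'$, and to $(y,v)\in Q$ the point $y$. By \eqref{eq:position}, an elementary map moves the assigned point by at most $3t_5$. Hence $k'(\Lambda_1(x,w),f(x))\leq3n_0t_5\leq\varepsilon$.
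\end{proof}

It remains to put the two constructions together.

\begin{proof}[Proof of Theorem~\ref{t:general}]
Choose $0<\varepsilon_1\leq1$ with $3\varepsilon_1+\varphi(\varepsilon_1)\leq\varepsilon$. Apply Proposition~\ref{p:stable} with $\varepsilon_1$ to obtain $\delta\leq\varepsilon_1$ and $\Lambda$. Apply Theorem~\ref{t:factor} with $\varepsilon_1$ to obtain $\Theta:\Om\times S\to\Om$ and $\Theta':\Om'\times S\to\Om'$. The homeomorphism $h=\Theta'\circ\Lambda\circ\Theta^{-1}$ is pointwise $M(\varphi,\varepsilon)$-bi-Lipschitz between length spaces, and hence $M$-bi-Lipschitz. For $z=\Theta(x,w)$ we have
\[
k'(h(z),f(z))\leq2\varepsilon_1+k'(f(x),f(z))\leq2\varepsilon_1+\varphi(\varepsilon_1)+\delta\leq\varepsilon.\qedhere
\]
\end{proof}

\section{An extension theorem}\label{s:extension}

This section proves Theorem~\ref{t:main}. Fix an $\eta$-quasisymmetric homeomorphism $f:H\to H$, and write $L=L_f$ and $\lambda(x,t)=t\,a_f(x,t)$. By quasisymmetry,
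\begin{equation}\label{eq:L}
L(x,t)\leq\eta\left(\frac{t}{|x-y|}\right)|f(x)-f(y)|,\qquad L(x,\theta t)\leq\eta(\theta)L(x,t)
\end{equation}
for $y\neq x$ and $t,\theta>0$. We begin with a Koebe estimate and a Harnack inequality for $a_f$. Averaging makes the Harnack constant tend to $1$ on small balls, and it makes $\lambda$ increase in $t$ at a definite rate.

\begin{lemma}\label{l:koebe}
Let $\alpha=\log2/\log T$ and $\beta=\log\eta(T)/\log T$.
\begin{enumerate}
\item We have $\lambda(x,t)\simeq L(x,t)$, and
\[
a_f(x,t)\simeq\frac{\dist\big(f(x),\partial f(B(x,t))\big)}{t}.
\]
\item If $\theta\geq1$, then $\theta^\alpha\leq\lambda(x,\theta t)/\lambda(x,t)\leq\theta^\beta$.
\item If $|x-x'|\leq\theta t$, then $\lambda(x',t)\leq(1+\eta(\theta))(1+\theta)^\beta\lambda(x,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:L}, because $\partial f(B(x,t))=f(\partial B(x,t))$. For (2), note that
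\[
\log\lambda(x,t)=\frac1{\log T}\int_t^{Tt}\log L(x,u)\,\frac{du}u-\frac{\log T}2.
\]
This function is locally absolutely continuous in $\log t$. Its derivative is $\log(L(x,Tt)/L(x,t))/\log T$ almost everywhere, and this lies in $[\alpha,\beta]$ by \eqref{eq:L} and the choice of $T$.

If $|x-x'|\leq\theta t$ and $u\geq t$, then
\[
L(x',u)\leq L(x,(1+\theta)u)+L(x,\theta u)\leq(1+\eta(\theta))L(x,(1+\theta)u).
\]
Averaging the logarithms gives $\lambda(x',t)\leq(1+\eta(\theta))\lambda(x,(1+\theta)t)$. Now (3) follows from (2).
\end{proof}

\begin{proposition}\label{p:solid}
The map $\hat f(x,t)=(f(x),\lambda(x,t))$ is a $\varphi$-solid self-homeomorphism of $\mathbb U=H\times(0,\infty)$, where $\varphi$ depends only on $\eta$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:koebe}(2), the map $\hat f$ is bijective. By \eqref{eq:k}, the hyperbolic distance between $(x,t)$ and $(x',t')$ is small if and only if
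\[
D:=\frac{|x-x'|}{t}+\Big|\log\frac{t'}{t}\Big|
\]
is small, quantitatively. Let $D'$ be the same expression for the image points, and let $\theta=|x-x'|/t$. By Lemma~\ref{l:koebe}(3),
\[
\Big|\log\frac{\lambda(x',t)}{\lambda(x,t)}\Big|\leq\chi(\theta):=\eta(\theta)+\beta\theta.
\]
Since $|f(x)-f(x')|\leq\eta(\theta)L(x,t)$, parts (1) and (2) of that lemma give $D'\lesssim\eta(D)+D$.

Conversely, if $x\neq x'$, then \eqref{eq:L} and part (1) give $1\lesssim\eta(1/\theta)D'$. So $\theta\to0$ as $D'\to0$, at a rate depending only on $\eta$. Part (2) gives $\alpha|\log(t'/t)|\leq D'+\chi(\theta)$. Thus $\hat f$ and $\hat f^{-1}$ are uniformly continuous, with moduli depending only on $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Theorem~\ref{t:approx} to $\hat f$ in the Hilbert space $H\times\R$, with $\varepsilon=1$. We obtain an $M$-quasihyperbolic homeomorphism $F:\mathbb U\to\mathbb U$, with $M=M(\eta)$ and $k_{\mathbb U}(F,\hat f)\leq1$. Extend $F$ by $f$ on $H\times\{0\}$ and by reflection to the lower half-space. Then $F$ is a bijection of $H\times\R$.

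Set $\lambda(x,0)=0$, and let $\rho(p)$ be the distance from $F(p)$ to $H\times\{0\}$. For $p=(x,t)$, \eqref{eq:k} gives
\begin{equation}\label{eq:height}
\rho(p)\simeq\lambda(x,|t|),\qquad|F(p)-(f(x),0)|\leq3\lambda(x,|t|).
\end{equation}
To prove \eqref{eq:main}, let $q=(x',t')$ and $d=|p-q|>0$.

\medskip
{\sc Case 1:} $d\leq|t|/(2M)$. The two points lie in the same half-space. Their hyperbolic distance is comparable to $d/|t|$, and it is at most $1/M$. The hyperbolic distance of their images is therefore comparable to $d/|t|$ and at most $1$. Hence
\[
|F(p)-F(q)|\simeq\rho(p)\,d/|t|\simeq d\,a_f(x,|t|)\simeq d\,a_f(x,|t|+d).
\]

\medskip
{\sc Case 2:} $d>|t|/(2M)$. Now $|t|,|t'|,|x-x'|\lesssim d$, so Lemma~\ref{l:koebe} gives
\[
\lambda(x',d)\simeq\lambda(x,d)\simeq d\,a_f(x,|t|+d).
\]
The bound $|F(p)-F(q)|\lesssim\lambda(x,d)$ follows from \eqref{eq:height}.

For the lower bound, let $0<\kappa\leq1/4$. If $|t|,|t'|\leq\kappa d$, then $|x-x'|\geq d/2$, and
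\[
|f(x)-f(x')|\gtrsim\lambda(x,d),\qquad\lambda(x,|t|)+\lambda(x',|t'|)\lesssim\kappa^\alpha\lambda(x,d).
\]
For a sufficiently small $\kappa=\kappa(\eta)$, these estimates and \eqref{eq:height} give $|F(p)-F(q)|\gtrsim\lambda(x,d)$.

Otherwise one of the two points, call it $p_1$, is at distance comparable to $d$ from $H\times\{0\}$. The other point either lies outside the open half-space containing $p_1$, or is at hyperbolic distance $\gtrsim1$ from $p_1$. The same alternative holds for the images, so $|F(p)-F(q)|\gtrsim\rho(p_1)\simeq\lambda(x,d)$. This proves \eqref{eq:main}.

\medskip
Finally, fix $p$ and consider the function
\[
d\longmapsto d\,a_f(x,|t|+d)=\frac{d}{|t|+d}\,\lambda(x,|t|+d).
\]
By Lemma~\ref{l:koebe}(2), the derivative of its logarithm with respect to $\log d$ is, almost everywhere, a convex combination of $1$ and a number in $[\alpha,\beta]$. So \eqref{eq:main} shows that $F$ is an $\eta'$-quasisymmetric homeomorphism, with
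\[
\eta'(\theta)=c^2\max\big\{\theta^{\min\{1,\alpha\}},\theta^{\max\{1,\beta\}}\big\}.\qedhere
\]
\end{proof}

\section{Applications}\label{s:applications}

We close with three consequences of the approximation theorem.

\subsection{Equivalence of domains}
In V\"ais\"al\"a's terminology \cite{V90}, a homeomorphism between proper subdomains is \emph{freely $\varphi$-quasiconformal} if its restriction to every subdomain is $\varphi$-solid. Applying Theorem~\ref{t:approx} to the map itself, we see that it can be replaced by one for which the Koebe estimate holds pointwise, without averaging.

\begin{cor}\label{c:fqc}
If two domains $\Om,\Om'\subsetneq H$ are freely $\varphi$-quasiconformally equivalent, then there is an $M(\varphi)$-quasihyperbolic homeomorphism $h:\Om\to\Om'$. In particular, for each $x\in\Om$, every limit point $\ell$ of $|h(y)-h(x)|/|y-x|$ as $y\to x$ satisfies
\[
\frac1M\frac{\dist(h(x),\partial\Om')}{\dist(x,\partial\Om)}\leq\ell\leq M\frac{\dist(h(x),\partial\Om')}{\dist(x,\partial\Om)}.
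\]
\end{cor}

\subsection{Quasi-isometries and uniform homeomorphisms}
Constant gauges give results for the whole space.

\begin{cor}\label{c:qi}
Let $L\geq1$ and $A>0$. Suppose that $f,g:H\to H$ both increase any distance $d$ to at most $Ld+A$, and that $f\circ g$ and $g\circ f$ move points by at most $A$. Then there is an $M(L)$-bi-Lipschitz homeomorphism $h$ of $H$ with $|h-f|\leq C(L)A$.

Moreover, every homeomorphism of $H$ that is uniformly continuous together with its inverse is a uniform limit of bi-Lipschitz homeomorphisms.
\end{cor}

\begin{proof}
For the first claim, let $\delta$ be given by Theorem~\ref{t:general} for $\varphi(t)=Lt$ and $\varepsilon=1$. Then $f$ is a $(\varphi,\delta)$-equivalence for the gauges $s=s'=A/\delta$. For the second claim, take $s=s'=1$ and let $\varepsilon\to0$.
\end{proof}

\begin{remark}
Corollary~\ref{c:qi}, and with it Theorem~\ref{t:general}, fails for maps between general Banach spaces. M.~Ribe \cite{Ri} constructed two uniformly homeomorphic separable spaces, exactly one of which is reflexive, and such spaces are not bi-Lipschitz homeomorphic \cite[Chapter~7]{BL}. We do not know for which Banach spaces Theorem~\ref{t:main} holds. Since Theorem~\ref{t:factor} has no analogue in $\R^n$, our argument also does not decide whether the constants in Theorem~\ref{t:TV} can be chosen independently of $n$.
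\end{remark}

\subsection{Reflections in quasiplanes}
The last application extends Ahlfors' reflection theorem.

\begin{cor}\label{c:reflection}
Let $\Pi\subset H$ be a closed hyperplane, let $f:H\to H$ be an $\eta$-quasisymmetric homeomorphism, and let $\Sigma=f(\Pi)$. Then there is an $M(\eta)$-bi-Lipschitz involution of $H$ that fixes $\Sigma$ pointwise and interchanges the two components of $H\setminus\Sigma$.
\end{cor}

\begin{proof}
Let $\Om_\pm$ be the two components, let $s=\dist(\cdot,\Sigma)$, and let $\iota$ be the orthogonal reflection in $\Pi$. By quasisymmetry,
\begin{equation}\label{eq:whitney}
|f(x)-f(x')|\leq\eta(\theta)\,s(f(x))\quad\text{if }|x-x'|\leq\theta\dist(x,\Pi).
\end{equation}
A similar estimate holds for $f^{-1}$. Hence the involution $u=f\circ\iota\circ f^{-1}$ restricts to a solid map $\Om_+\to\Om_-$, quantitatively. Taking $\theta=2$ in \eqref{eq:whitney}, we get $|u(y)-y|\lesssim s(y)$. Thus $s(u(y))\lesssim s(y)$, and by symmetry $s(u(y))\simeq s(y)$.

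Let $h:\Om_+\to\Om_-$ be given by Theorem~\ref{t:approx} for $u$ and $\varepsilon=1$. By \eqref{eq:k},
\begin{equation}\label{eq:refl}
|h(y)-y|\lesssim s(y)\simeq s(h(y)).
\end{equation}
Define an involution $J$ by $J=h$ on $\Om_+$, $J=h^{-1}$ on $\Om_-$, and $J=\id$ on $\Sigma$. Since $h$ is quasihyperbolic, \eqref{eq:refl} gives $\Lip J\lesssim1$ off $\Sigma$, with respect to the norm. For $z\in\Sigma$ and $y\in H$, it gives $|J(y)-z|\lesssim s(y)+|y-z|\leq2|y-z|$. So $\Lip J\lesssim1$ everywhere, and $J=J^{-1}$ is Lipschitz.
\end{proof}

\end{document}
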